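\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\title{The collapse threshold for random groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\tmu}{\tilde\mu}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\begin{abstract}
We locate Gromov's phase transition at density $1/2$ to within a factor
$1+o(1)$ in the number of relators. For $m$ generators, $q=2m-1$, and
relators of length $l\to\infty$, the critical number is
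\[
 N_c=\frac{q(q+1)}{\gamma\,(q-1)^2}\cdot\frac{q^{l/2}}{l^3},
 \qquad \gamma=2\min_{t>0}\frac{I_0(t)}{t^2}=1.051\ldots,
\]
where $I_0$ is the modified Bessel function.

(a) With $(1+\eps)N_c$ relators, a random group has order at most two.

(b) With $(1-\eps)N_c$ relators, it is infinite, and has a non-elementary
hyperbolic quotient.

With $o(N_c)$ relators the group itself is hyperbolic. With $cN_c$
relators, $0<c<1$, and $l$ even, it is hyperbolic with probability
bounded away from both $0$ and $1$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
The theory of random groups starts from a theorem of Gromov. Fix $m\geq2$
generators, put $q=2m-1$, and impose $q^{dl}$ random relators of length $l$.
For large $l$, the group is typically infinite and hyperbolic if $d<1/2$,
and of order at most two if $d>1/2$ \cite[9.B]{Gro}, \cite{Oll04}.

Below density $1/2$ the geometry of these groups can be measured. Mackay
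\cite{Mac12} showed that the conformal dimension of the boundary is at most
$Cl/(1-2d)$, and that it tends to infinity with $l$ at small densities. It
is now known to have order $l$ at every density $0<d<1/2$ \cite{Mac16,Fro}.
The factor $1/(1-2d)$ comes from the isoperimetric inequality of Gromov and
Ollivier, which gives no information at $d=1/2$. What happens there is one
of the basic problems in Ollivier's survey \cite[IV.a]{Oll05}.

The best result that we know of is due to Duchin, Jankiewicz, Kilmer,
Leli\`evre, Mackay and S\'anchez \cite{DJKLMS}, who built on unpublished
work of Kozma. For $N$ relators, they proved that the group is infinite and
hyperbolic if $N\leq q^{l/2-Cl^{2/3}\log^{1/3}l}$, and that it collapses if
$N\geq q^{l/2}\,l^{-1/4}\log_q l$.

In this paper we close this gap. The collapse happens at an explicit
constant multiple of $q^{l/2}/l^3$. Hyperbolicity is lost at the same scale
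but at an earlier point, so that there is a range in which random groups
can be infinite without being hyperbolic.

\subsection{Statement of results}
Throughout, $S$ is a fixed set of $m\geq2$ generators and $q=2m-1$.

\begin{definition}
Given $N=N(l)$, a \emph{random group with $N$ relators} is
$G=\langle S\mid R\rangle$, where $R$ is a list of $N$ independent uniformly
random cyclically reduced words of length $l$. An event holds
\emph{asymptotically almost surely (a.a.s.)} if its probability tends to $1$
as $l\to\infty$.
\end{definition}

Let $I_0(t)=\sum_{k\geq0}(t/2)^{2k}/(k!)^2$, let $t_0=2.58\ldots$ minimize
$I_0(t)/t^2$ on $(0,\infty)$, and put
\[
 \gamma=\frac{2I_0(t_0)}{t_0^2},\qquad
 \theta=\frac{(q-1)^2}{q(q+1)},\qquad
 N_c=\frac{q^{l/2}}{\gamma\,\theta\, l^3}.
\]
For two generators, $N_c\approx2.85\cdot3^{l/2}/l^3$.

\begin{theorem}\label{thm-main}
Fix $c>0$, and let $G$ be a random group with $N$ relators.
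\begin{enumerate}
\item If $c>1$ and $N\geq cN_c$, then a.a.s.\ $G$ is trivial or $\Z/2\Z$.
\item If $c<1$ and $N\leq cN_c$, then a.a.s.\ $G$ has a torsion-free
non-elementary hyperbolic quotient. In particular, $G$ is infinite.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm-hyp}
Let $G$ be a random group with $N$ relators, where $N\to\infty$. Let
$\mathcal H$ be the event that the presentation is aspherical, that $G$ is
non-elementary, and that its Cayley graph is $l^{C_0}$-hyperbolic, where
$C_0$ is a suitable absolute constant.
\begin{enumerate}
\item If $N=o(N_c)$, then $\mathcal H$ holds a.a.s.
\item If $N/N_c\to c\in(0,1)$, then the probability of $\mathcal H$ is
bounded away from zero.
\item If $N/N_c\to c\in(0,1)$ along even $l$, then the probability that $G$
contains $\Z^2$ is bounded away from zero.
\end{enumerate}
\end{theorem}

By the estimate in \cite[Section 1.3]{Mac12}, on the event $\mathcal H$ the
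conformal dimension of $\partial_\infty G$ is at most a fixed power of $l$.
Thus a polynomial bound persists all the way to the threshold. We do not
know the correct exponent. Nor do we know whether the groups in (3) are
hyperbolic relative to their virtually $\Z^2$ subgroups.

There are parallel questions in other models. For random triangular groups,
the collapse is known to have a sharp threshold \cite{AFL}, and there is an
upper bound for it \cite{ALS}. For random simplicial $2$-complexes, Luria
and Peled \cite{LP} bounded the threshold for simple connectivity from above
by counting planar triangulations, and conjectured that their bound is
sharp. Our proof of Theorem~\ref{thm-main}(1) follows their idea. The main
work here is the matching lower bound.

\subsection{Outline of proof}
A typical diagram made of $A$ relators is a trivalent planar map with
integer edge lengths, in which every face has perimeter $l$. Such maps are
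counted by Kontsevich's volumes of moduli space, and this is where $I_0$
comes from. The expected number of diagrams with a given short boundary word
and $A$ \emph{distinct} relators is roughly $(N/N_c)^A$. Above $N_c$, a
second moment argument produces these diagrams.

Below $N_c$ we prove an isoperimetric inequality,
Proposition~\ref{prop-iso}, for diagrams whose area is polynomial in $l$.
The difficulty is that a diagram may repeat relators. The method of Gromov
and Ollivier deals with this by sorting the relators by multiplicity, but it
loses at least a power of $l$ per face. We can only afford a factor
$1+o(1)$.

We first use their method, with a concave weight, to show that nearly every
letter of a relator is glued to the same partner in most of its occurrences.
These regular gluings assemble the distinct relators into surfaces, which we
call \emph{patches}. The planarity of the diagram forces the patches to have
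small genus, so they can be counted with the sharp constant.

The remaining gluings need not be consistent from one occurrence to the
next, and there are too many of them to ignore. We use them to predict the
letters of the relators, and combine the conflicting predictions by the
``specialists'' algorithm of Freund, Schapire, Singer and Warmuth
\cite{FSSW}. A diagram with short boundary would make its relators more
predictable than random words can be.

The exception is a diagram which wraps around a small torus or Klein bottle.
These surfaces do occur, and we pass to a quotient of $G$ to remove them.

\subsection{Outline of paper}
Section~\ref{sec-count} contains the enumeration, and
Section~\ref{sec-collapse} proves the collapse. Tori are removed in
Section~\ref{sec-tori}. We find the patches of a diagram in
Section~\ref{sec-runs}, prove the isoperimetric inequality in
Section~\ref{sec-predict}, and finish the proofs in Section~\ref{sec-end}.

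Logarithms are natural, $l$ is assumed large, and $C$ denotes a constant
independent of $l$ which may change from line to line. We fix the scale
\[
 \Lambda=\lceil\exp((\log\log l)^4)\rceil .
\]
It exceeds every power of $\log l$, while $\log\Lambda=o(\sqrt{\log l})$.

\section{Counting surfaces made of relators}\label{sec-count}

\subsection{Counting labellings}
The number of cyclically reduced words of length $l$ lies between $q^l$ and
$q^l+q$. A \emph{slot} of a cyclic word is the position of one of its
letters. A \emph{tie} identifies two intervals of slots of the same length,
in the same direction or in opposite directions. It \emph{holds} if the
intervals spell the same word when read in the identified directions.

\begin{lemma}\label{lem-label}
\begin{enumerate}
\item Suppose that ties among $j$ words of prescribed lengths divide their
slots into $k$ equivalence classes. Then at most $2^jq^k$ lists of reduced
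words satisfy the ties.
\item Take $E$ paths, each of length at least $\log l$, with total length
$L$. Join $3V$ of their $2E$ ends in triples. The number of ways to label
the paths by reduced words, so that the three letters leaving each triple
point are distinct, is
\[
 q^L(\theta+o(1))^{E/3}e^{O(2E-3V)}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), choose the letters in order. Only the first slot of each class
offers a choice, and it offers at most $q$ unless it begins a word.

There are $q^{n-1}/(q+1)+O(1)$ reduced words of length $n$ with given first
and last letters \cite[Section 2.2]{Mac12}. So the number in (2) is
\[
 \big((q+1)q(q-1)\big)^V(q+1)^{2E-3V}\,q^L
 \Big(\frac{1+o(1)}{q(q+1)}\Big)^E.\qedhere
\]
\end{proof}

\subsection{Planar maps with given perimeters}
Let $n\geq4$, and let $\mathbf b=(b_1,\ldots,b_n)$ be positive integers with
even sum. For a trivalent map $M$ on the oriented sphere with $n$ numbered
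faces, let $P_M(\mathbf b)$ be the polytope of positive edge lengths which
give face $i$ perimeter $b_i$. It lies in an affine space of dimension
$2n-6$. We normalize volume so that the lattice of integer vectors with all
perimeters zero has covolume one. The genus zero case of Kontsevich's
formula \cite{Kon}, in the normalization of Norbury \cite{Nor}, is
\begin{equation}\label{eq-kon}
 \sum_M\operatorname{vol}P_M(\mathbf b)
 =(n-3)!\sum_{k_1+\cdots+k_n=n-3}\ \prod_{i=1}^n
 \frac{(b_i/2)^{2k_i}}{(k_i!)^2}.
\end{equation}
Let $\mathcal M(\mathbf b;s)$ be the number of such maps equipped with
integer edge lengths, all at least $s$, and perimeters $\mathbf b$.

\begin{lemma}\label{lem-vol}
\begin{enumerate}
\item $\mathcal M(\mathbf b;2)\leq(n-3)!\,(l/t_0)^{2n-6}\prod_iI_0(t_0b_i/l)$.
\item If $n$ is even, $n\to\infty$ and $n\leq l^{1/10}$, then
\[
 \mathcal M(l,\ldots,l;\sqrt l)\geq n!\,(\gamma/2-o(1))^n\,l^{2n-6}.
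\]
\end{enumerate}
\end{lemma}
\begin{proof}
The matrix taking lengths to perimeters is the incidence matrix of the dual
graph. This graph is connected and not bipartite, so the affine space
contains an integer point.

Any real vector $x$ in the kernel is within $\ell^\infty$ distance $2$ of an
integer vector in the kernel. Indeed, lift $x/2$ to the bipartite double
cover, round it using total unimodularity, and add the two lifts of each
edge. So the lattice has a fundamental domain of $\ell^\infty$ radius at
most $2$, and $\mathcal M(\mathbf b;2)$ is at most \eqref{eq-kon}. The sum
on the right of \eqref{eq-kon} is the coefficient of $u^{2n-6}$ in
$\prod_iI_0(b_iu)$. Evaluating at $u=t_0/l$ gives (1).

When all $b_i=l$, the closure of $P_M$ is $l$ times a fractional perfect
matching polytope, so its vertices have coordinates in $\frac l2\Z$. If
$P_M$ is non-empty, it therefore contains a point with all coordinates at
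least $l/6n$. Shrink $P_M$ towards this point by the factor $1-l^{-1/3}$.
This keeps a proportion $1-o(1)$ of the volume, and makes all coordinates at
least $\sqrt l+2$. Hence $\mathcal M(l,\ldots,l;\sqrt l)$ is at least
$1-o(1)$ times \eqref{eq-kon}. Finally, the probability distribution
proportional to $(t_0/2)^{2k}/(k!)^2$ has mean one, by the choice of $t_0$.
The local limit theorem shows that the coefficient of $u^{2n-6}$ in
$I_0(u)^n$ is $(\gamma/2-o(1))^n$.
\end{proof}

\subsection{Patches}
\begin{definition}
A \emph{patch} is a connected complex obtained from $F\geq1$ based, oriented
$l$-gons by $E$ ties, no two of whose $2E$ intervals share a slot. These
ties are the \emph{runs} of the patch. The intervals, possibly empty,
between consecutive tied intervals are its \emph{gaps}. A single polygon of
length at most $l$, with no runs and one gap, also counts as a patch.
\end{definition}

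A run is \emph{long} if its length is at least $\Lambda$, and \emph{short}
otherwise. If $E\geq1$, shrinking every gap to a point gives a map on a
closed surface, possibly non-orientable, whose corners are the gaps. Let
$g=2-\chi$ be its Euler genus. A vertex of this map is \emph{clean} if it
has degree three and its three gaps are empty. We use the following
quantities.
\begin{itemize}
\item $E_1$ is the number of long runs.
\item $\beta$ is the number of bipartite components of the graph whose
vertices are the polygons and whose edges are the long runs.
\item $d$ is the number of short runs, plus the sum of the degrees of the
vertices which are not clean.
\item $\xi=\sum_v\xi(v)$, where $\xi(v)$ is $0$ in degree one, $1$ in degree
two, and $\deg v-3$ otherwise.
\item $\err=1+d\log\Lambda+g\log(2+E)+\sum\log(2+|I|)$, where the sum is
over the non-empty gaps $I$.
\end{itemize}
If $E=0$ we set $g=d=\xi=0$. For $E\geq1$, Euler's formula reads
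$E=3F-3\chi+\sum_v(3-\deg v)$. So in all cases
\begin{equation}\label{eq-EF}
 3F-6-d\leq E\leq3F+3g+2d.
\end{equation}

We need two counts of patches. The first gives the correct power of $l$, and
the second gives the correct constant.

\begin{proposition}\label{prop-count}
There is an absolute constant $K_1$ such that for each $\eta>0$ there is
$K=K(\eta)$ with the following property. Put
\[
 \kappa_1=(E_1+\beta)\log l+K_1F,\qquad
 \kappa_2=(E+\xi)\log l+(\log\gamma+\eta)F.
\]
Then for $i=1,2$, the sum of $\exp(-\kappa_i-K\err)$ over all isomorphism
classes of patches is at most $1/100$.
\end{proposition}
\begin{proof}
Patches with $E=0$ are dealt with by the term for their gap. For the others
we may fix $F,E,g$ and $d$. A sum over gap lengths is always taken with the
weights $(2+|I|)^{-K}$, so it costs a constant per non-empty gap.

A map is obtained from a plane tree by adding $g$ edges to get a map with
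one face, and then adding non-crossing chords in that face. So there are at
most $C^E(2+E)^{Cg}$ maps. Choose the gaps, and the short runs with their
lengths. The perimeter conditions on the long runs have rank $F-\beta$, and
so have at most $l^{E_1-F+\beta}$ solutions. Base points and orientations
give a factor $(2l)^F$. Together with \eqref{eq-EF}, this proves the case
$i=1$.

For $i=2$, take $\eta'>0$ small in terms of $\eta$. If $F\leq1/\eta'$ or
$d+g\geq\eta'F$, repeat the count above, treating all runs as long. The
graph of runs is bipartite only if all vertices of the map have even degree,
in which case $\xi\geq1$. The factor $e^{K_1F}$ is absorbed by $K\err$. So
from now on assume that $F>1/\eta'$ and $d+g<\eta'F$.

\vspace{2mm}
{\noindent\textbf{Step 1:}} Make the map trivalent.

Replace each vertex of degree at least four by a trivalent tree. Replace
each of the $n'\leq d$ vertices of degree one or two by a cycle bounding a
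new face. Give the new edges length $2$, and call the resulting map $M$.

\vspace{2mm}
{\noindent\textbf{Step 2:}} Make the map planar.

A graph with $n$ vertices and Euler genus $g$ becomes planar on deleting
$O(\sqrt{gn})$ vertices \cite{DV}. A planar graph with $n$ vertices falls
into components of size at most $k$ on deleting $O(n/\sqrt k)$ vertices
\cite{LT}. Apply these results to the dual graph of $M$. At most $g$ of the
resulting unions of faces are non-planar surfaces, and we delete their faces
too. For suitable $k$ and $\eta'$, we have deleted at most $\eta F$ faces.

The edges of the deleted faces cut the surface into planar regions. Discard
from these edges a set which joins the regions together in a tree, and then
repeatedly discard leaves. We are left with a graph $T$, of length at most
$\eta Fl+Cd$ and with degrees two and three, whose complement is connected
and planar. Cut along $T$, cap the $h$ boundary circles, and suppress the
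vertices of degree two. This gives a trivalent planar map $M'$ with
$F+n'+h$ faces and with edge lengths at least $2$.

Since $\chi(T)=h-g$, we have $h\leq g$, and apart from its circle components
$T$ consists of $3(g-h)$ arcs. To recover $M$ from $M'$ we need the pattern
in which these are glued, their lengths, and one position on each cap. For a
circle component we need its length, and one position fewer. Altogether
there are $3g-2h$ numerical parameters, and at most
$(2+E)^{Cg}l^{3g-2h}$ choices.

\vspace{2mm}
{\noindent\textbf{Step 3:}} Count.

Number the $F$ polygons and the $n'$ small faces. Each patch has at least
$F!\,n'!/F$ distinct numberings. First record, for each face, its number of
new edges and the lengths of its non-empty gaps, and record the pattern and
lengths of $T$. This fixes the perimeters of $M'$. Then choose $M'$, the
positions on the caps, the locations of the new edges and the non-empty
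gaps, and the base points and orientations.

Choosing $Cd$ items out of $CF$ costs at most $e^{\eta F+Kd}$. Also
$I_0(t+t')\leq I_0(t)e^{t'}$, so the product in Lemma~\ref{lem-vol}(1) is at
most $I_0(t_0)^Fe^{C\eta F+Cd}$. As
$(F+n'+h)!/(F!\,n'!)\leq\binom{F+n'}{n'}(2F)^h$, the weighted number of
patches is at most
\[
 e^{C\eta F+Kd+K}(2+E)^{Cg}\,(2l)^F\,l^{3g-2h}\,
 (\gamma/2)^F\,l^{2(F+n'+h)-6}.
\]
The exponent of $l$ is $3F-3\chi+2n'=E+\xi$. Here $C$ is absolute, so
rescaling $\eta$ completes the proof.
\end{proof}

\section{Collapse above the threshold}\label{sec-collapse}

\begin{proof}[Proof of Theorem~\ref{thm-main}(1)]
We may assume that $N=\lceil cN_c\rceil$. It is enough to show that a.a.s.\
$uv=1$ in $G$, for any $u,v\in S^{\pm1}$ with $v\neq u^{-1}$.

Let $F=2\lceil\log^2l\rceil$. A \emph{plan} consists of $F$ of the $N$
indices, and a gluing of the corresponding based, oriented $l$-gons into a
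trivalent sphere whose arcs have length at least $\sqrt l$. In each plan,
select one unit edge near the middle of an arc and slit it open, dividing
that arc into two. The plan \emph{succeeds} if the relators agree along all
the arcs and the slit reads $uv$. In that case $uv=1$ in $G$.

By Lemmas~\ref{lem-label}(2) and~\ref{lem-vol}(2), the number $W$ of
successful plans satisfies
\begin{align*}
 \Ex W&\geq\tfrac12\tbinom NF(2l)^F\,\mathcal M(l,\ldots,l;\sqrt l)\,
 q^{-Fl/2}(\theta-o(1))^F\\
 &\geq(c-o(1))^Fl^{-6}\longrightarrow\infty .
\end{align*}
Plans with disjoint index sets are independent. Condition on the success of
one plan, and consider a second plan which shares an index with it. There
are at most $l^{CF}$ plans on any given index set.

\vspace{2mm}
{\noindent\textbf{Case 1:}} The second plan has $j$ new indices, $0<j<F$.

Its new polygons meet its old ones along at least $\sqrt l/3$ edges. As in
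Lemma~\ref{lem-label}(1), it succeeds with probability at most
$C^Fq^{-jl/2-\sqrt l/6}$. There are at most $N^j\leq q^{jl/2}$ choices of
the new indices.

\vspace{2mm}
{\noindent\textbf{Case 2:}} The two plans have the same indices.

Each arc of a successful plan is a tie which holds and cannot be prolonged,
because the relators are cyclically reduced. So if both plans succeed, two
arcs which share a pair of slots are equal. As the plans differ, some arc of
the second shares no pair with an arc of the first. Each pair of this arc
identifies two distinct edges of the first plan, and each edge occurs in at
most two such pairs. The number of classes of slots therefore drops by at
least $\sqrt l/6$, and by Lemma~\ref{lem-label} the conditional probability
is at most $C^Fq^{-\sqrt l/6}$.

\vspace{2mm}
Thus $\operatorname{Var}W\leq(1+l^{CF}q^{-\sqrt l/6})\,\Ex W$, and a.a.s.\
$W>0$ by Chebyshev's inequality.
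\end{proof}

\section{Removing the tori}\label{sec-tori}

From now on we fix $c<1$ and $B\geq1$, and assume that $N\leq cN_c$.
Constants may depend on $m$, $c$ and $B$.

A \emph{small surface} is a patch with $E\geq1$, $d=0$, $g\leq2$ and
$F\leq\sqrt{\log l}$, whose polygons are labelled by distinct members of $R$
so that its runs hold. It is a closed trivalent surface with
$3F-6\leq E\leq3F$. By Lemma~\ref{lem-label}(2) and
Proposition~\ref{prop-count}, with $\eta$ small, the expected number of
small surfaces is at most
\begin{equation}\label{eq-tori}
 C\sum_{F\geq1}F^C\Big(\gamma e^{2\eta}l^3\cdot\theta q^{l/2}\cdot
 \frac N{q^l}\Big)^F\leq C\,\frac N{N_c}.
\end{equation}

Choose a maximal family of small surfaces with pairwise disjoint sets of
relators, starting with as many one-face tori as possible. Let $R'$ be the
list of relators not used by this family. Let $Q$ list the cyclic reductions
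of the words on the runs of the family. Then $\langle S\mid R'\cup Q\rangle$
is a quotient of $G$, and there is no small surface with labels in $R'$. We
call the members of both $R'$ and $Q$ relators, of the first and second
\emph{kind} respectively. For a word $\sigma$ of a given kind, put
\[
 \omega(\sigma)=Nq^{-l}\ \text{ (first kind)},\qquad
 \omega(\sigma)=l^{B+1}q^{-|\sigma|}\ \text{ (second kind)}.
\]

\begin{lemma}\label{lem-moment}
Fix $j\leq l^B$ words $\sigma_1,\ldots,\sigma_j$ and their kinds. The
expected number of ways to find them as distinct members of $R'\cup Q$ is at
most $\prod_i\omega(\sigma_i)$.
\end{lemma}
\begin{proof}
Suppose that $i$ of the words are of the second kind. There are at most
$l^{Bi}$ ways to group them according to the surface they come from. The
expected number of small surfaces carrying a given group of $i'$ words, of
total length $L$, is at most
$C^{\sqrt{\log l}}(3\log l)^{i'}q^{-L}\leq l^{i'}q^{-L}$. The surfaces and
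the words of the first kind use disjoint sets of indices, so these bounds
multiply.
\end{proof}

\begin{lemma}\label{lem-generic}
A.a.s.\ the following statements hold.
\begin{enumerate}
\item Every word in $Q$ has length at least $\Lambda/2$.
\item No word in $R$ is a square, and no patch with $F\in\{2,3\}$, $E\leq3$
and all gaps empty can be labelled by distinct members of $R$.
\item Suppose that $J\subset R'\cup Q$, $|J|\leq l^B$, and that $u$ ties
which hold divide the slots of $J$ into $k$ classes. Then
\[
 k-\tfrac12\sum_{\sigma\in J}|\sigma|\ \geq\
 \tfrac12\sum_{\sigma\in J\cap Q}|\sigma|-C(|J|+u)\log l .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The expected number of exceptions to (1) is at most
$C^{\sqrt{\log l}}q^{-\Lambda/4}$. In (2) there are $O(l^4)$ patches, and
each can be labelled in $O(l^{-3F})$ ways on average. The expected number of
squares is $O(l^{-3})$. In (3) there are at most $l^{C(|J|+u)}$ choices of
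lengths and ties. By Lemmas~\ref{lem-label}(1) and~\ref{lem-moment}, each is
realized with probability at most $2^{|J|}q^k\prod\omega(\sigma)$. Now take
a union bound, using $N\leq q^{l/2}$.
\end{proof}

\section{Runs in a minimal diagram}\label{sec-runs}

\subsection{Outline}
Fix a sublist $Q'\subset Q$. A \emph{diagram} $D$ is a sphere glued, in a
way compatible with the labels, from $A\geq1$ \emph{faces} labelled by
relators in $R'\cup Q'$, and at most one \emph{outer} polygon. The outer
label is cyclically reduced and has length $b$. If there is no outer
polygon, we set $b=0$.

A diagram with $b>0$ is \emph{minimal} if no van Kampen diagram for its
outer label over $R'\cup Q'$ has fewer faces. A diagram with $b=0$ is
\emph{minimal} if it has the fewest faces among those which are non-trivial
in $\pi_2$ of the presentation complex. Our goal in this section and the
next is the following inequality.

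\begin{proposition}\label{prop-iso}
Let $0<a<2\log(1/c)/\log q$. A.a.s., for every $Q'\subset Q$, every minimal
diagram with $A\leq l^B$ satisfies $b\geq aA$.
\end{proposition}

We assume the conclusions of Lemma~\ref{lem-generic}, and suppose that $D$
is a minimal diagram with $A\leq l^B$ and $b<aA$.

The \emph{type} of a face is the relator labelling it. Let $\mu(\sigma)$ be
the number of faces of type $\sigma$, and write $\mu(x)=\mu(\sigma)$ for a
slot $x$ of $\sigma$. We ignore relators with $\mu=0$. Each unit edge of $D$
has two \emph{sides}, and a side in a face is a copy of a slot. Let $n(x,y)$
be the number of edges whose sides are copies of $x$ and $y$. A minimal
diagram is reduced, which says that $n(x,x)=0$. There are no vertices of
degree one, so the vertices of degree at least three divide the $1$-skeleton
into at most $3A$ \emph{arcs}.

\subsection{Regular pairs}
A pair $\{x,y\}$ of slots of relators in $R'$ is \emph{regular} if
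$n(x,y)>\frac23\max\{\mu(x),\mu(y)\}$. Each slot lies in at most one regular
pair.

\begin{lemma}\label{lem-regular}
All but $CA\log^2l$ edges of $D$ join regular pairs.
\end{lemma}
\begin{proof}
For $t=1,2,\ldots$, let $J_t=\{\sigma:\mu(\sigma)\geq t\}$. Choose two faces
of each type, uniformly and independently. On $J_t$, impose one tie for each
arc of a chosen face which has both sides of types in $J_t$. Let there be
$u_t$ ties and $k_t$ classes. Then $\sum_t(|J_t|+\Ex u_t)\leq CA$, and
Lemma~\ref{lem-generic}(3) bounds $k_t$ from below. We bound it from above
in two ways.

First, order the slots by decreasing multiplicity. Then $k_t$ is at most the
number of slots of $J_t$ which, in the first chosen face, are not glued to
an earlier slot. Put $\tau=1/\log l$, multiply by
$t^{1-\tau}-(t-1)^{1-\tau}\leq1$, sum over $t$, and take expectations. An
edge joining an earlier slot $x$ to a later slot $y$ contributes
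$\frac12(\mu(x)^{-\tau}-\mu(y)^{-\tau})\leq0$ to the resulting bound for the
left side of Lemma~\ref{lem-generic}(3). An edge on the outer polygon
contributes at most $\frac12$. Since $e^{-B}\leq\mu^{-\tau}\leq1$, we obtain
\begin{equation}\label{eq-logratio}
 \sum_{\{x,y\}}n(x,y)\Big|\log\frac{\mu(x)}{\mu(y)}\Big|
 +\sum_{\sigma\in Q'}\mu(\sigma)|\sigma|\leq CA\log^2l .
\end{equation}

Second, $k_t$ is the sum, over the slots $x$ of $J_t$, of the reciprocal of
the size of the class of $x$. Let $a_t(x)$ be the proportion of copies of
$x$ which are not glued to a slot of $J_t$. The class of $x$ has at least
two elements if one of its chosen partners lies in $J_t$. It has at least
three if both do and they are different. So the expected reciprocal is at
most
\[
 \frac12+a_t(x)-\frac16\Big(1-\sum_y\frac{n(x,y)^2}{\mu(x)^2}\Big).
\]
The sum of all the $a_t(x)$ is at most $b$ plus the first sum in
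\eqref{eq-logratio}. Summing over $t$, this time without weights, gives
\begin{equation}\label{eq-best}
 \sum_x\big(\mu(x)-\max_yn(x,y)\big)\leq CA\log^2l .
\end{equation}

Suppose that $n(x,y)\geq0.9\mu(x)$ but that $\{x,y\}$ is not regular. Then
either $\mu(y)\geq1.35\mu(x)$, or one of the two slots is of the second
kind. So \eqref{eq-logratio} and \eqref{eq-best} imply the lemma.
\end{proof}

\subsection{Choosing runs}
We now choose ties $\rho$ which hold between relators of $R'$, with pairwise
disjoint intervals, each containing a regular pair. These will be our
\emph{runs}. Write $|\rho|$ for the length of $\rho$. If $\rho$ ties
$\sigma$ to $\sigma'$, its \emph{weight} is
$w(\rho)=\max\{\mu(\sigma),\mu(\sigma')\}$.

A \emph{standard copy} of $\rho$ is a path in $D$ along which whole copies
of its two intervals are glued as $\rho$ prescribes. Let there be $n(\rho)$
of these. The other
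\[
 f(\rho)=\mu(\sigma)+\mu(\sigma')-2n(\rho)
\]
copies of its intervals are \emph{failures}. An edge of $D$ is
\emph{standard} if it lies in a standard copy of a run.

A system of runs is \emph{saturated} if no run can be prolonged by a pair of
unused slots, and no run continues another. We can saturate any system by
prolonging and merging. By Lemma~\ref{lem-generic}(2), a run never continues
itself.

\begin{lemma}\label{lem-runs}
After regluing $D$ into another minimal diagram with the same polygons, we
can find $\lambda$ with $\log l\leq\lambda\leq\Lambda^{o(1)}$, and a
saturated system of runs of length at least $\lambda$, with the following
properties.
\begin{enumerate}
\item $n(\rho)>\frac23w(\rho)$ for every run, and every edge which joins two
slots identified by a run is standard.
\item At most $CA\lambda\log^2l$ edges are not standard.
\item The runs can be divided into two sets. In the first,
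$\sum f(\rho)\leq CA/(\lambda\log^8l)$. In the second,
\[
 \sum w(\rho)\leq CA/\log^2l+y/\log\log l,
\]
where $y$ is the total weight of the short runs.
\end{enumerate}
\end{lemma}
\begin{proof}
Begin with the maximal ties consisting of regular pairs. At the end of such
a tie, either the next slot lies in no regular pair, or an arc ends there in
at least a third of the faces of that type. By Lemma~\ref{lem-regular}, the
total weight of these ties is at most $CA\log^2l$.

The \emph{size} of a run is the number of regular pairs in it. Let
$\lambda_i=(\log l)^{10i}$. At stage $i=1,2,\ldots$, delete the runs of size
less than $\lambda_i$, and then saturate. Let $y_i$ be the total weight of
the short runs after stage $i$, and $x_i$ the weight of those among them of
size less than $\lambda_{i+1}$. Then $y_{i+1}\leq y_i-x_i$. So for some
$i\leq6(\log\log l)^2$ we have
\[
 x_i\leq A/\log^2l+y_i/\log\log l.
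\]
Stop after this stage, and put $\lambda=\lambda_i$. The slots which are not
in a regular pair of a run have total multiplicity at most
$CA\lambda\log^2l$.

Suppose an edge of $D$ joins a pair of slots of a run, but the two sides
which come next in that run are not glued to each other. They lie on two
edges with the same label leaving a common vertex. Glue them together, and
glue their former partners together. This is a diamond move \cite{CH}. It
gives one or two spheres, and it preserves the $2$-chain in the Cayley
complex. By minimality we get one sphere, and this is again a minimal
diagram.

Repeating the move extends the edge to a standard copy. This disturbs no
other standard copy, and no edge joining a pair of another run. In each run,
choose a regular pair $\{x,x'\}$ with $n(x,x')$ maximal, and extend every
edge joining this pair. Then continue with any other edges until (1) holds.
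The multiplicities have not changed. By the choice of these pairs and
Lemma~\ref{lem-regular},
\[
 \sum_\rho f(\rho)\cdot\operatorname{size}(\rho)\leq CA\log^2l .
\]
This gives (2). For (3), let the first set consist of the runs of size at
least $\lambda_{i+1}$. The remaining short runs have weight $x_i$, and the
remaining long runs have weight at most $CA\lambda\log^2l/\Lambda$.
\end{proof}

\subsection{Layers and patches}
We round the multiplicities at random. Let $\eps=1/(\lambda\log^4l)$, choose
$U\in[0,1]$ uniformly, and put
\[
 \tmu=\frac{\eps}{1-e^{-\eps}}\,
 \exp\big(\eps\lfloor\eps^{-1}\log\mu+U\rfloor-\eps U\big).
\]
This is monotone in $\mu$, with $\tmu=(1+O(\eps))\mu$ and $\Ex\tmu=\mu$. The
relators with a given value of $\tmu$ form a \emph{layer}. There are at most
$\Lambda$ layers, and we number them so that $\tmu_1>\tmu_2>\cdots$.

A run joining different layers is a \emph{link}. The other runs are
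\emph{inner}, and they glue the relators of each layer into patches. The
intervals of the links lie in the gaps of these patches. Our error term will
be
\[
 X=\frac A{\log^2l}+\sum_\rho f(\rho)+\sum_{\text{links }\rho}w(\rho).
\]
The probability that $\rho$ is a link is at most $Cf(\rho)/(\eps w(\rho))$.
So Lemma~\ref{lem-runs}(3) gives
\begin{equation}\label{eq-X}
 \Ex X\leq CA/\log^2l+Cy/\log\log l .
\end{equation}

Let $\Gamma$ be the following planar graph. Take the $1$-skeleton of $D$,
suppress the vertices of degree two which are not ends of standard copies,
and replace each vertex of degree at least four by a trivalent tree. By
saturation, each remaining vertex of degree two is next to a failure. Hence
\begin{equation}\label{eq-Gamma}
 \Gamma\text{ has at most }3A-3+CX\text{ edges.}
\end{equation}
Let $H$ be the set of edges of $\Gamma$ which are not standard copies of
long inner runs, and let $s=|H|$. Note that $y\leq\frac32s$. For a function
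$\phi$ on patches, write $\av\phi=\sum_P\tmu(P)\phi(P)$, where the sum is
over the patches $P$ of all the layers.

\begin{lemma}\label{lem-euler}
For every value of $U$, we have:
\begin{enumerate}
\item $\av d\leq C(s+X)$ and $\av{\max\{g-2,0\}}\leq CX$;
\item $\av1\leq C(s+X)+2A/\sqrt{\log l}$;
\item $\av{E+\xi}\leq3A+CX$;
\item $\av{E_1+\beta}\leq3A-s/3+CX$.
\end{enumerate}
\end{lemma}
\begin{proof}
When counting polygons or runs, we can interchange $\tmu$, $\mu$ and
$n(\rho)$ with a total error $O(X)$. By Lemma~\ref{lem-runs}(2), only $O(X)$
faces have $\Lambda/2$ or more non-standard edges. These include all faces
of the second kind.

(1) If the end of a standard copy lies over a vertex which is not clean,
then it meets $H$ or has degree two. Standard copies of short runs belong to
$H$. This bounds $\av d$.

Given a patch $P$ with $E\geq1$, glue the faces of $D$ with types in $P$
along the standard copies of its runs, and shrink the rest of their
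boundaries to points. As $D$ is planar, the result is a union of spheres.
Each of its vertices either contains a failure, or covers a vertex of $P$,
and a vertex of $P$ is covered by at most $\max_P\mu$ vertices. Comparing
Euler characteristics gives $\av{\max\{-\chi,0\}}\leq CX$.

(2) Patches with $E=0$ contribute $O(X)$. Those with $d\geq1$ or $g\geq3$
are controlled by (1). Every other patch has $F>\sqrt{\log l}$, since $R'$
carries no small surface.

(3) Delete from $\Gamma$ the interiors of the standard copies of all inner
runs. A component $T$ of what remains, which meets $r$ of their ends, has at
least $r-3$ edges. It has at least $r$ edges if it is not a tree. Give each
end lying over a vertex $v$ the charge $\xi(v)/\deg v\leq1$. By
\eqref{eq-Gamma}, it suffices to show that the charge at $T$ is at most its
number of edges, with $O(X)$ exceptions.

We may therefore assume that $T$ is a tree containing no failure and no copy
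of a link. Then its ends cover a single vertex $v$, say $h$ times. The
$h$-th power of the word read along the gaps at $v$ is freely trivial, so
that word is freely trivial too. This is impossible if $\deg v=1$, as the
relators are cyclically reduced. It is impossible if $\deg v=2$, by
saturation. So the charge is $h(\deg v-3)\leq r-3$.

(4) By \eqref{eq-Gamma}, we need $\av\beta\leq2s/3+CX+3$. Each edge of $H$
has four \emph{flags}, one for each choice of a side and an end. Take a
bipartite component of the graph of long inner runs, with $k$ edges and with
multiplicities close to $\mu$. It is enough to find $6\mu$ flags in the
faces of these types, up to a total error $O(X)$. So we may ignore failures,
links and vertices of degree two.

If $k=0$, the component is a single polygon. Apart from $O(X)$ exceptions,
each of its copies has at least three sides in $H$, and so six flags.

Suppose that $k\geq1$. Since the component is bipartite, a vertex of
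$\Gamma$ meets at most two ends of copies of its long runs, and there are
two flags next to those ends. So each end gets at least one flag, which
suffices if $k\geq3$.

If $k=1$, the two gaps are non-empty, so each end gets two flags. The two
faces along a standard copy form a disc. The boundary of this disc has a
third vertex, which supplies two more flags. The only exception is when
$\Gamma$ is a theta graph, and this is covered by the term $3$.

If $k=2$, consider a vertex meeting two ends, and follow its edge in $H$. If
the far vertex does not also meet two ends of long inner runs, we find there
a third flag which is next to no such end. Then each end gets at least $3/2$
flags, as required. Otherwise, the four ends surround a vertex whose corners
read $\emptyset,z,\emptyset,z^{-1}$, for some word $z$. This covers a vertex
of degree two or four in the patch formed by the two runs. In degree two,
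$z=z^{-1}$ is empty, contradicting saturation. In degree four, gluing $z$ to
$z^{-1}$ closes up the patch, contradicting Lemma~\ref{lem-generic}(2).
\end{proof}

\section{Predicting letters and an isoperimetric inequality}\label{sec-predict}

\subsection{Specialists}
Letters $x_1,x_2,\ldots$ are revealed one at a time. We have a probability
space of \emph{experts}. Before each letter, every expert either sleeps, or
proposes a probability distribution for that letter. We use the following
form of a result from \cite{FSSW}.

\begin{lemma}\label{lem-experts}
There is a rule for forming distributions $p_n$ from the past and the
current proposals, with the following property. Suppose the experts in a set
of measure $\alpha>0$ are all awake at exactly the times $n\in W$, and all
propose $p_n'$. Then
\[
 \sum_{n\in W}-\log p_n(x_n)\leq\sum_{n\in W}-\log p'_n(x_n)+\log(1/\alpha).
\]
\end{lemma}
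\begin{proof}
Start with weight one on every expert. Let $p_n$ be the weighted average of
the current proposals, or the uniform distribution if their total weight is
zero. If $p_n(x_n)>0$, multiply the weight of each awake expert by the
probability it gave to $x_n$, divided by $p_n(x_n)$. The total weight
remains one, so $\alpha\prod_{n\in W}p'_n(x_n)/p_n(x_n)\leq1$.
\end{proof}

We call $-\log p_n(x_n)\geq0$ the \emph{loss} at time $n$.

\subsection{Random relators cannot be predicted}
The definitions in this subsection do not refer to $D$ or to $R$. Fix a
small $\eta>0$, on which constants may now depend, and put
\[
 \kappa=\eta\kappa_1+(1-\eta)\kappa_2+K\err.
\]
By Proposition~\ref{prop-count} and convexity, $\sum e^{-\kappa}\leq1/100$.
Fix one representative of each isomorphism class of patches, with numbered
polygons.

A \emph{skeleton} $\cY$ is a sequence of layers, each of which is a
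non-empty sequence of these patches, with at most $l^B$ polygons in all. A
polygon without runs may be marked as being of the second kind. Some
disjoint intervals in the gaps are marked as \emph{ports}, and some disjoint
pairs of ports in different layers are tied. Put
\[
 \pi(\cY)=l^{-C_1\cdot\#\text{ports}}\prod_Pe^{-\kappa(P)}.
\]
If $C_1=C_1(B)$ is large enough, then $\sum_\cY\pi(\cY)\leq1$.

The \emph{variables} of $\cY$ are its slots, identified according to its
runs and tied ports. Each variable belongs to the first layer in which it
occurs. A \emph{free interval} is a maximal interval of slots in no run or
port. Divide each run, port and free interval into \emph{atoms} of length
$\Lambda$, where the last atom may be shorter. A port tied to an earlier one
inherits its atoms. We list the variables layer by layer and atom by atom,
using a fixed rule which never looks at later layers.

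Each patch $P$ determines a connected graph $\mathcal T(P)$. Its nodes are
the runs, ports and free atoms of $P$, and it has an edge for each pair of
these intervals which are consecutive along a polygon.

We shall predict the letters on the variables. An expert will be given by a
set of variables on which it is awake, and a probability distribution on the
labellings of that set. Its proposals are the successive conditional
distributions. There are three sorts of expert.

\begin{enumerate}
\item[(I)] The expert is awake on one port or one atom, and uses the uniform
distribution on reduced words. It takes $O(\log l)$ bits to describe.

\item[(II)] The expert names a layer $i$, and lists some runs in it. It is
awake on all the other runs of that layer. It uses the uniform distribution
on their labellings by reduced words which have distinct letters at each
clean vertex not meeting the list. If $i\leq\Lambda$, it takes
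$O(\log\Lambda)$ bits, plus $O(\log l)$ bits for each listed run.

\item[(III)] The expert is awake on a set of at most $\Lambda^7$ atoms,
specified by three lists.
\begin{itemize}
\item The first names individual atoms, at $O(\log l)$ bits each.
\item The second names oriented edges of the graphs $\mathcal T(P)$, at
$O(\log l)$ bits each. It selects the free atoms which can be reached from
the tail of a listed edge without crossing a listed edge.
\item The third names patches, and selects all their free atoms. A patch is
named by the number $i$ of its layer, and a uniform random number
$u\in(0,1]$. It is the patch in position $\lceil un_i\rceil$, where $n_i$ is
the number of patches in layer $i$.
\end{itemize}
The expert also records the lengths of its atoms, in order, and some ties
between subintervals of them. This takes $O(\log\Lambda)$ bits for each atom
and each tie. It uses the uniform distribution on the labellings of the
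atoms by reduced words which satisfy the ties.
\end{enumerate}

A prefix-free encoding, together with the random numbers $u$, makes the
experts a probability space which does not depend on $\cY$. An expert falls
asleep for good once its description conflicts with what it has seen. The
behaviour of each expert on the first $i$ layers depends only on those
layers and their letters. The same is therefore true of the rule from
Lemma~\ref{lem-experts}. Let $p_\cY(x)$ be the probability that this rule
gives to a labelling $x$ of all the variables.

A labelling $x$ spells a word $\sigma$ on each polygon. Let $r(\cY,x)$ be
the number of ways to find these words as distinct members of $R'\cup Q$, of
the indicated kinds. Define
\[
 Z=\sum_{\cY}\sum_x\pi(\cY)\,p_\cY(x)\,
 \frac{r(\cY,x)}{\prod_\sigma\omega(\sigma)}.
\]
Lemma~\ref{lem-moment} shows that $\Ex Z\leq1$. So a.a.s.
\begin{equation}\label{eq-Z}
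 Z\leq\log l,
\end{equation}
and we assume this from now on.

\subsection{The relators of $D$ can be predicted}
Return to the diagram $D$, and fix $U$. Identify each of its patches with
the chosen representative. Any ordering of the patches within each layer now
gives a labelled skeleton, whose ports are the intervals of the links.

For a variable $v$ or a run $\rho$, let $\tmu(v)$ or $\tmu(\rho)$ be the
value of $\tmu$ on the first layer in which it occurs. Thus
$\Ex\tmu(\rho)=w(\rho)$ and $f(\rho)\leq\tmu(\rho)$. Let $L$ be the number
of non-standard edges of $D$ which have a side in a face. We write $\Delta$
for any quantity bounded above by
\[
 C(s\log\Lambda+X\log l)+o(A),
\]
uniformly in $D$, $U$ and the ordering.

\begin{lemma}\label{lem-loss}
For every ordering of the patches,
\begin{multline*}
 \sum_v\tmu(v)\loss(v)\leq
 \Big(L+\sum_\rho\big(\tmu(\rho)-f(\rho)\big)|\rho|\Big)\log q\\
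 +A\log\theta+\sum_i\tmu_i\,n_i\log n_i+\Delta .
\end{multline*}
\end{lemma}
\begin{proof}
Losses are non-negative. So we may add up inequalities from
Lemma~\ref{lem-experts} with any non-negative weights, provided that each
variable $v$ is covered with total weight at least $\tmu(v)$.

\vspace{2mm}
{\noindent\textbf{Step 1:}} Cover each run $\rho$ with weight
$\tmu(\rho)-f(\rho)$.

For a link, use an expert of sort (I). For layer $i$ and each
$h\in[0,\tmu_i]$, use the expert of sort (II) which lists the inner runs
with $f(\rho)>h$, and integrate over $h$. By Lemma~\ref{lem-label}(2), the
inequality \eqref{eq-EF} and Lemma~\ref{lem-euler}, the total contribution
is at most
\[
 \sum_\rho\big(\tmu(\rho)-f(\rho)\big)|\rho|\log q+A\log\theta+\Delta.
\]

Also cover each free atom with weight $\max\{\tmu-\mu,0\}$, using sort (I).
This costs at most $C\eps L\log l=o(A)$, by Lemma~\ref{lem-runs}(2).

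Call a copy of an atom in a face of $D$ a \emph{tile} if the atom is free,
or if the copy lies in a failure. The tiles partition the non-standard sides
of the faces. By Lemma~\ref{lem-euler}, the number of tiles is at most
$C(s+X+A/\sqrt{\log l})$. It remains to cover each atom once for each of its
tiles.

\vspace{2mm}
{\noindent\textbf{Step 2:}} Divide $D$ into small pieces.

Form a graph whose nodes are the tiles and the standard copies of inner
runs. Join two nodes if they are consecutive along a face, or if they are
tiles which share an edge of $D$. This graph is planar, and it has at most
$CA\log^2l$ nodes. By \cite{LT}, we can remove at most $A/\Lambda^3$ nodes
so that every component has at most $\Lambda^7$ nodes. These components, and
the removed nodes taken one at a time, are our \emph{pieces}. At most
$A/\Lambda^2$ edges of $D$ join tiles in different pieces.

For a piece $\Pi$ and an atom $I$, let $\nu_\Pi(I)$ be the number of tiles
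in $\Pi$ which are copies of $I$, and number these tiles. For each $h\geq1$
we use an expert of sort (III), awake on the atoms with $\nu_\Pi(I)\geq h$,
provided that there are any. These experts give the required cover.

\vspace{2mm}
{\noindent\textbf{Step 3:}} Choose their ties.

Order the atoms by decreasing $\nu_\Pi$, and order the variables along each
atom. Consider an edge of $D$ with both sides in tiles of $\Pi$. Its sides
are copies of different variables, by Lemma~\ref{lem-runs}(1) and because
$D$ is reduced. \emph{Charge} the edge to the side with the later variable.

Give the expert $(\Pi,h)$ the identifications made by the edges charged to
the tiles numbered $h$. The earlier variable of such an edge has
$\nu_\Pi\geq h$, so the expert is awake on it. Each charge removes one
choice from the count in Lemma~\ref{lem-label}(1). Hence the losses of all
these experts add up to at most
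\[
 (L+A/\Lambda^2)\log q+\#\text{tiles}\leq L\log q+\Delta .
\]
The identifications form $O(s+\#\text{tiles})$ ties in all, so recording the
lengths and ties costs $\Delta$.

\vspace{2mm}
{\noindent\textbf{Step 4:}} Name their atoms.

We name the atoms of runs and ports individually. There are $O(X)$ tiles in
failures, so this costs $\Delta$.

For the free atoms, define $\nu_\Pi$ on all the nodes of $\mathcal T(P)$. On
a run, let it count the standard copies in $\Pi$, and on a port, let it be
zero. If two nodes are consecutive along a relator, then their copies in any
face of that type lie in the same piece, unless one of them is a failure, a
port or a removed node. Therefore
\[
 \sum_\Pi\ \sum_P\ \sum_{\text{edges }\{I,I'\}\text{ of }\mathcal T(P)}
 |\nu_\Pi(I)-\nu_\Pi(I')|\leq CX .
\]
We describe the set $\{\nu_\Pi\geq h\}$ by listing the edges which leave it,
and the patches which it contains entirely. In total $O(X)$ edges are
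listed, at a cost $\Delta$. A patch in layer $i$ is listed at most
$(1+C\eps)\tmu_i$ times, at a cost of $\log n_i+C\log\Lambda$ each time. By
Lemma~\ref{lem-euler}(2), these costs add up to at most
$\sum_i\tmu_in_i\log n_i+\Delta$.
\end{proof}

\subsection{The isoperimetric inequality}
The term $\sum\tmu_in_i\log n_i$ will be repaid by our freedom to reorder
the patches.

\begin{proof}[Proof of Proposition~\ref{prop-iso}]
Consider the first $t$ layers. Their $\prod_{i\leq t}n_i!$ orderings make
distinct contributions to $Z$, all with the same value $\pi_t$ of $\pi$. Let
$\overline{\loss}$ denote the loss averaged over the orderings. By
\eqref{eq-Z} and the inequality of arithmetic and geometric means,
\[
 \sum_\sigma\log\frac1{\omega(\sigma)}+\sum_{i\leq t}\log n_i!
 \leq\log\frac1{\pi_t}+\sum_v\overline{\loss}(v)+\log\log l,
\]
where $\sigma$ and $v$ range over the first $t$ layers. The loss of a
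variable does not depend on $t$. Multiply by $\tmu_t-\tmu_{t+1}$, taking
$\tmu=0$ after the last layer, and sum over $t$. Using
Lemma~\ref{lem-loss}, together with $n\log n\leq\log n!+n$ and
$\tmu_1\leq\av1$, we obtain
\begin{multline}\label{eq-master}
 \sum_\sigma\tmu(\sigma)\log\frac1{\omega(\sigma)}\leq
 \Big(L+\sum_\rho\big(\tmu(\rho)-f(\rho)\big)|\rho|\Big)\log q\\
 +A\log\theta+\av\kappa+\Delta .
\end{multline}

We claim that $\av{\err}\leq\Delta$. Gaps of length at least $\Lambda$ have
total weight $O(X)$, and a patch has at most $d+1$ non-empty gaps. Patches
with $g\geq3$ contribute $O(X\log l)$ to $\av{g\log(2+E)}$. If $g\leq2$,
then \eqref{eq-EF} gives $\log(2+E)\leq F/\log\Lambda+C(d+\log\Lambda)$. So
the claim follows from Lemma~\ref{lem-euler}(1) and (2). Parts (3) and (4)
of that lemma now give
\[
 \av\kappa\leq A\big(3\log l+\log\gamma+(K_1+1)\eta\big)
 -\tfrac13\eta\,s\log l+\Delta .
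\]
On the other hand, $N\leq cN_c$ and Lemma~\ref{lem-generic}(1) show that,
for relators of both kinds,
\[
 \log\frac1{\omega(\sigma)}\geq\tfrac12|\sigma|\log q+3\log l
 +\log\frac{\gamma\theta}c .
\]

Substitute these bounds into \eqref{eq-master}, and take the expectation
over $U$. By \eqref{eq-X} and $y\leq\frac32s$, we have
$\Ex\Delta\leq o(\log l)\,\Ex s+o(A)$. The first term is absorbed by
$-\frac13\eta\log l\cdot\Ex s$. Since $w(\rho)-f(\rho)\leq n(\rho)$,
counting the edges of $D$ gives
\[
 L+\sum_\rho\big(w(\rho)-f(\rho)\big)|\rho|
 \leq\frac12\Big(b+\sum_\sigma\mu(\sigma)|\sigma|\Big).
\]
After cancelling, we are left with
\[
 A\big(\log(1/c)-(K_1+1)\eta-o(1)\big)\leq\tfrac12\,b\log q .
\]
As $K_1$ is absolute, we could have chosen $\eta$ so small that this
contradicts $b<aA$.
\end{proof}

\section{Random groups below the threshold}\label{sec-end}

We use the following weak form of Gromov's local-to-global principle, as
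quantified by Ollivier; see \cite[Theorem 60]{Oll05} and \cite{Oll04}.

\begin{theorem}\label{thm-ltg}
There is an absolute constant $p$ with the following property. Take a finite
presentation with relators of length at most $l$, and $0<a\leq1$. Suppose
that $|w|\geq a\Area(w)$ for every trivial word $w$ with
$\Area(w)\leq(2l/a)^p$. Then $\Area(w)\leq(2l/a)^p|w|$ for every trivial
word $w$, and the Cayley graph is $(2l/a)^p$-hyperbolic.
\end{theorem}

\begin{proposition}\label{prop-asph}
There is an absolute constant $C_0$ such that if $N\leq cN_c$ with $c<1$,
then a.a.s., for every $Q'\subset Q$, the presentation
$\langle S\mid R'\cup Q'\rangle$ is aspherical and has an
$l^{C_0}$-hyperbolic Cayley graph.
\end{proposition}
\begin{proof}
Hyperbolicity follows from Proposition~\ref{prop-iso} and
Theorem~\ref{thm-ltg}.

For some absolute constant $p'$, the Rips complex at scale $l^{p'}\geq l$ is
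contractible \cite[III.$\Gamma$.3.23]{BH}. Map its $2$-skeleton to the
Cayley complex, sending edges to geodesics and triangles to fillings of
least area. The second homology of the Cayley complex is then generated by
two sorts of sphere. The first are the images of the boundaries of
$3$-simplices. The second consist of a $2$-cell, together with the image of
a triangulation of its boundary polygon.

These spheres have area at most $l^B$, for an absolute constant $B$. So if
$\pi_2\neq0$, there is a minimal diagram with $b=0$ and $1\leq A\leq l^B$.
This contradicts Proposition~\ref{prop-iso}.
\end{proof}

A group with a finite aspherical presentation is torsion-free. If there are
more relators than generators, its Euler characteristic exceeds one, so it
is neither trivial nor $\Z$.

\begin{proof}[Proof of Theorem~\ref{thm-main}(2)]
By adding relators, we may assume that $N=\lfloor cN_c\rfloor$. By
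\eqref{eq-tori}, a.a.s.\ $|R'|\geq N-l>m$. So Proposition~\ref{prop-asph}
shows that the quotient $\langle S\mid R'\cup Q\rangle$ of $G$ is
torsion-free, non-elementary and hyperbolic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-hyp}]
If there is no small surface, then $R'=R$. So for (1) and (2) it suffices to
estimate the probability of this event. In case (1) it tends to one, by
\eqref{eq-tori}.

For (2), fix $c<c'<1$. Include each cyclically reduced word of length $l$ in
a random set, independently and with probability $c'N_cq^{-l}$. We can
couple this set with $R$ so that a.a.s.\ the members of $R$ are distinct and
lie in it. As in \eqref{eq-tori}, the expected number of small surfaces
labelled by this set is bounded. The presence of a given surface is an
increasing event of probability $o(1)$. By Harris's inequality, the
probability that none is present is bounded away from zero.

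For (3), there are at least $l^3/C$ one-face tori with three runs, each of
length at least $l/10$. Each has at least $q^{l/2}/C$ cyclically reduced
labellings. As in Case 2 of Section~\ref{sec-collapse}, two different ones
have at most $2q^{l/2-l/20}$ labellings in common. So at least
$l^3q^{l/2}/C$ words label such a torus, and with probability bounded away
from zero one of them lies in $R$.

When this happens, the family chosen in Section~\ref{sec-tori} contains a
one-face torus. Up to cyclic permutation, its relator is
\[
 e_1e_2e_3e_1^{-1}e_2^{-1}e_3^{-1}=[x,y],\qquad
 x=e_1e_2,\quad y=e_3e_1^{-1}.
\]
Let $Q'$ be $Q$ without the word coming from $e_3$. Then
$\langle S\mid R'\cup Q'\rangle$ is a torsion-free quotient of $G$ in which
$x=1$ and $y=e_3$. Moreover $e_3\neq1$ there, since otherwise the aspherical
presentation $\langle S\mid R'\cup Q\rangle$ would have a redundant relator.
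Omitting $e_2$ instead gives a quotient in which $y=1$ and $x$ has infinite
order. So the commuting elements $x$ and $y$ generate a copy of $\Z^2$ in
$G$.
\end{proof}

\end{document}
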